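\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}[thm]{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Oc}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\db}{\bar\partial}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Invariance of plurigenera in Fujiki's class $\Cc$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32G05; Secondary 32J27, 32U40, 14E30}
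\keywords{Deformations of complex structures, plurigenera, Fujiki's class, volumes of $(1,1)$-classes}

\begin{abstract}
We prove that the plurigenera are constant in a flat family of compact complex varieties which have canonical singularities and lie in Fujiki's class $\Cc$. No K\"ahler or Moishezon condition is put on the total space. This confirms a conjecture of Rao and Tsai and, for smooth families, the class $\Cc$ form of the conjecture of Siu and Nakayama. The main step is a semicontinuity theorem for the degree of the canonical class, read off from the volume of the blow-up of the diagonal. The proof uses the recent transcendental Morse inequality and the recent existence of good K\"ahler minimal models.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction: main results and background}

Plurigenera do not change under bimeromorphic maps, so one would like a theorem on their deformation invariance whose hypothesis does not change either. Rao and Tsai proved such a theorem for Moishezon manifolds and proposed the following general form.

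\begin{con}[{\cite[Conjecture 1.10]{RT}}]\label{conj}
Plurigenera are constant in a flat family over a disk whose fibers have canonical singularities and lie in Fujiki's class $\Cc$.
\end{con}

A compact complex variety is in the \emph{class $\Cc$} if it is bimeromorphic to a compact K\"ahler manifold. Its \emph{$m$-genus} $P_m$ is $h^0(mK)$ of any resolution. A \emph{family} is a proper flat morphism $\pi:\X\to\Delta$ onto the unit disk with connected fibers $X_t$. We put $\Delta^*=\Delta\setminus\{0\}$. \emph{Very general} points of $\Delta$ are those outside a countable set.

\subsection{Summary of the main results}
We prove Conjecture \ref{conj} in all dimensions.

\begin{mthm}\label{main}
Let $\pi:\X\to\Delta$ be a family whose fibers are normal varieties in the class $\Cc$ with canonical singularities. Then for every $m\ge1$ the function $t\mapsto P_m(X_t)$ is constant.
\end{mthm}

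The Main Theorem of \cite{RT} treats smooth families of Moishezon manifolds, and families with canonical singularities having uncountably many fibers of general type. In the second case all fibers are Moishezon as well \cite[\S3.4]{RT}, so Theorem \ref{main} contains both. For smooth families we obtain the class $\Cc$ form of the conjecture of Siu and Nakayama, see \cite[Chapter VI, Conjecture 1.1]{N04} and \cite[Conjecture 1.11]{RT}.

\begin{cor}
In a smooth family of compact complex manifolds in the class $\Cc$, the plurigenera and the Kodaira dimension are constant, and every pluricanonical form on a fiber extends to the total space.
\end{cor}

The last assertion follows from Grauert's base change theorem. The class $\Cc$ hypothesis cannot be dropped \cite{Nak}. Our proof uses it on the nearby fibers too, and we do not decide whether it is enough to impose it on a single fiber.

Two inputs come from recent preprints. One is Tosatti's transcendental Morse inequality (Theorem \ref{volumes}(i)). The other is the existence of good minimal models for K\"ahler manifolds (Theorem \ref{mmp}), which enters only in Subsection \ref{proof}.

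\subsection{Strategy of the proof}
The methods known for K\"ahler fibers start from a K\"ahler class on $X_0$ and deform it. Here only a modification $S$ of $X_0$ is K\"ahler, and $S$ need not deform. We therefore go in the other direction, in four steps.

The \emph{first} step carries a K\"ahler class $\beta$ on a modification $Y$ of a general fiber along a radius toward $t=0$, keeping its intersection numbers fixed (Section \ref{s-transport}). The K\"ahler forms in these classes have limits, which are currents on $S$.

The \emph{second} step shows that the limit has volume at most $\beta^n$ (Section \ref{s-volume}). We count almost holomorphic sections of a smooth line bundle whose class is close to $k\beta$. The index theorem bounds their number from above on $Y$, and a local construction bounds it from below on $S$.

The \emph{third} step compares volumes on the blow-ups of the diagonals of $Y\times Y$ and $S\times S$. The leading terms agree by the second step. The next term is the degree of the canonical class, and it can only drop in the limit (Theorem \ref{degree}). For a curve this is the semicontinuity of the genus, seen through the self-intersection of the diagonal.

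The \emph{fourth} step applies this inequality to classes coming from a good minimal model of the general fiber. It shows that the pluricanonical forms on $S$ which extend have asymptotically no additional base points. Hodge theory then extends all the others.

\subsection{Background and related works}
Iitaka \cite{Ii} settled surfaces. Levine \cite{Le} and Nakayama \cite{N87} studied the class $\Cc$ by Hodge theory on cyclic covers, under further assumptions, and Lemma \ref{extend} uses their method. Siu \cite{S98,S02} proved the invariance for smooth projective families, and Takayama \cite{Ta} for Moishezon morphisms whose fibers have canonical singularities. Rao--Tsai \cite{RT} replaced the hypothesis on the morphism by hypotheses on the fibers; for smooth families, uncountably many Moishezon fibers suffice \cite{Ra}. Koll\'ar \cite{Ko} treated small deformations of a projective variety of general type.

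In 2026, Li--P\u aun--Wang--Zhou \cite{LPWZ}, Liu--Wan \cite{LW}, Hu--Liu \cite{HL1} and Li--Rao \cite{LR} proved versions of Siu's conjecture for smooth families with K\"ahler total space or K\"ahler fibers. Feng--Li--Rao \cite{FLR} treated K\"ahler threefolds with canonical singularities. Chen--Rao--Wang \cite{CRW} treated degenerations with nef canonical bundle which are bimeromorphic to a K\"ahler family. These results do not cover Conjecture \ref{conj}, even for smooth families.

Several of our tools are borrowed. The transport of K\"ahler classes is due to Demailly--P\u aun \cite{DP}, who also used the diagonal to produce positivity. Almost holomorphic sections were used for transcendental classes by Laeng \cite{La}, following Demailly \cite{De85}. The combination of duality, Yau's theorem and the Cauchy--Schwarz inequality in Lemma \ref{margin} and Appendix \ref{app} follows Chiose \cite{Chi} and Popovici \cite{Po}. The convexity argument in Lemma \ref{compact} is familiar from polarized degenerations, see \cite{Li}.

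\section{Preliminaries: volumes and degenerations}

We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\db$, and write $T_\ac$ for the absolutely continuous part of a positive current $T$. Pull-backs are often left out of the notation. Since $\det^{1/n}$ is concave, a lower bound $T_\ac^n\ge\nu$ by a continuous volume form passes to weak limits \cite{Bo}.

\subsection{Quoted results}

\begin{thm}\label{volumes}
Let $Y$ be a compact K\"ahler manifold of dimension $n$.
\begin{enumerate}[(i)]
\item \cite{To} If $\alpha$ and $\gamma$ are nef, then $\vol(\alpha-\gamma)\ge\alpha^n-n\,\alpha^{n-1}\cdot\gamma$.
\item \cite{WN} Let $E\subset Y$ be a smooth connected hypersurface. Suppose that $\alpha$ contains K\"ahler currents $T$ with analytic singularities not containing $E$. Then
$\frac{d}{ds}\big|_{s=0}\vol(\alpha+sE)=n\sup_T\int_E(T|_E)_\ac^{n-1}$.
\item \cite{Bo,BEGZ} A closed positive current $T\in\alpha$ satisfies $\int T^n_\ac\le\vol(\alpha)$. If $\alpha$ is nef and $\gamma$ is a smooth closed semipositive $(1,1)$-form, then $\int\gamma\wedge T_\ac^{n-1}\le\gamma\cdot\alpha^{n-1}$.
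\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem A]{DGG}}]\label{uniform}
Let $(Y,\Omega)$ be a compact K\"ahler manifold of dimension $n$ and $\nu$ a smooth probability volume form. Suppose that $\int e^{-a\psi}d\nu\le A$ for all $\Omega$-psh $\psi$ with $\sup\psi=0$, where $a>0$. Then the oscillation of the solution of $(\Omega+dd^c\varphi)^n=(\int\Omega^n)\nu$ is bounded in terms of $n,a,A$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{HL2}}]\label{mmp}
A compact K\"ahler manifold $Y$ has a bimeromorphic contraction to a normal compact K\"ahler space $Y'$ such that, on a common resolution, $K_Y-K_{Y'}$ is effective and exceptional over $Y'$, and one of the following holds:
\begin{enumerate}[(i)]
\item $K_{Y'}$ is semiample;
\item $-K_{Y'}$ is ample relative to a fibration onto a K\"ahler space of smaller dimension.
\end{enumerate}
\end{thm}

Hu--Liu deduce Theorem \ref{mmp} from the work of Hacon--Xie \cite{HX} and OpenAI's good Zariski decomposition theorem \cite{OAI}. See also \cite{HW,LR}.

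\subsection{Models}
Let $\pi$ be as in Theorem \ref{main}, with fibers of dimension $n\ge2$; the case of curves is trivial. It suffices to show that $P_m(X_0)=P_m(X_t)$ for very general $t$ near $0$. So we may shrink $\Delta$ and make base changes $t\mapsto t^d$. By semistable reduction there is then a projective modification $\X'\to\X$ from a manifold, smooth over $\Delta^*$, such that $X'_0$ is a reduced simple normal crossing (snc) divisor and $X'_t$ is a resolution of $X_t$ for $t\ne0$.

A \emph{model} is a manifold $\X''$ with a projective modification $\X''\to\X'$ which is an isomorphism over $\Delta^*$, such that $X''_0=\sum b_EE$ has snc support and the strict transform $S$ of $X_0$ is K\"ahler. Blow-ups of $S$ are induced by blow-ups of the total space. Hence models exist, and $S$ can be made to dominate any given modification of $X_0$. We have $b_S=1$. Every $E$ is projective over a subvariety of $X_0$, so it is in the class $\Cc$.

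On a model we fix the following data:
\begin{itemize}
\item $\partial S=\sum_{E\ne S}E|_S$ and $S^\circ=S\setminus\partial S$;
\item a Hermitian form $\omega$ on $\X''$ which is K\"ahler on $S$;
\item $h=\sum_{E\ne S}\log|s_E|^2\le0$, where $s_E$ is the canonical section of $\Oc(E)$;
\item a smooth trivialization of the family near $S^\circ$, by which a compact set $K\subset S^\circ$ is viewed in $X'_t$ for small $t$;
\item a smooth probability measure $\nu_0$ with compact support in $S^\circ$.
\end{itemize}
A function $\psi$ on $X'_t$ is \emph{normalized} if $\int\psi\,d\nu_0=0$.

\begin{lemma}\label{hodge}
After shrinking $\Delta$, the following hold.
\begin{enumerate}[(i)]
\item The local system $H^2(X'_t,\R)$ is constant, say with fiber $H$, and the Hodge decomposition of $H\otimes\mathbb C$ extends real analytically to $t=0$.
\item There is a linear map $a\mapsto\theta(a)$ from $H$ to smooth real $(1,1)$-forms on $\X'$ such that $\theta(a)|_{X'_t}$ is closed and represents $a$ whenever $a\in H^{1,1}(X'_t)$.
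\item If $t_i\to0$ and $\sigma_i\in H^{2,0}(X'_{t_i})$ converge in $H\otimes\mathbb C$, then the forms $\sigma_i$ converge on compact subsets of $S^\circ$ to a holomorphic form on $S$. This form depends linearly on the limit class.
\end{enumerate}
\end{lemma}

\begin{proof}
Steenbrink's theory uses only the Hodge decomposition on the strata, so it applies in the class $\Cc$; see \cite[Chapter 11]{PS} and \cite[Theorem 3.13]{N87}. Thus the sheaves $R^q\pi_*\Omega^p_{\X'/\Delta}(\log X'_0)$ are locally free and commute with base change. There are also morphisms of mixed Hodge structures
$$H^2(S)\longleftarrow H^2(X'_0)\longrightarrow H^2_{\lim}.$$
The singularities of $X_0$ are rational, hence so are those of $\X$ by Elkik's theorem. Therefore $H^2(X'_0,\Oc)=H^2(X_0,\Oc)=H^2(S,\Oc)$, and both arrows are isomorphisms on $\mathrm{Gr}^0_F$. So the Hodge numbers of $H^2_{\lim}$ satisfy $h^{0,0}=h^{0,1}=0$. Hodge symmetry on $X'_t$ gives $h^{2,0}+h^{2,1}+h^{2,2}=h^{0,2}=h^{2,0}$. Hence $H^2_{\lim}$ is pure of weight two. The logarithm of the unipotent monodromy lowers weights, so it vanishes. This proves (i).

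Let $X^{[j]}$ be the disjoint union of the $j$-fold intersections of components of $X'_0$. The weight two row of the weight spectral sequence for $H^\bullet_{\lim}$ contains the one for $H^\bullet(X'_0)$. The quotient complex is $H^0(X^{[2]})\to H^0(X^{[3]})\to H^0(X^{[4]})\to\cdots$. Its cohomology at $H^0(X^{[3]})$ is $W_0H^2(X'_0)=0$. So $H^2(\X',\R)\to H$ is onto.

Lift $a\in H$ linearly to a closed real $2$-form $\tilde a$ on $\X'$. Write $\tilde a^{0,2}=\sum f_j(t)e_j+\db b$, where the forms $e_j$ represent a basis of $R^2\pi_*\Oc_{\X'}$. If $a\in H^{1,1}(X'_t)$, all $f_j(t)$ vanish. So $\theta(a)=(\tilde a-db-d\bar b)^{1,1}$ satisfies (ii).

In (iii) the limit is a logarithmic form on $S$. By strictness its class in $H^2(S^\circ)$ comes from $F^2H^2(X'_0)$, hence from a holomorphic form on $S$. The two forms agree, because logarithmic forms inject into $H^2(S^\circ)$.
\end{proof}

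\begin{lemma}\label{compact}
Let $t_i\to0$ in $\Delta^*$. Let $\theta_i\to\theta$ be a $C^\infty$-convergent sequence of real $(1,1)$-forms on a model, with $\theta_i$ closed on $X'_{t_i}$. Let $\psi_i$ be normalized $\theta_i$-psh functions on $X'_{t_i}$. Then
$$\psi_i\le C_0(1-h)\quad\text{for large }i,$$
where $C_0$ depends only on the model and a bound for $\theta$. Along a subsequence $\psi_i\to\psi$ in $L^1_{\rm loc}(S^\circ)$, and there is an $\R$-divisor $D=\sum_{E\neq S}D_EE$ with $|D_E|\le C_0$ such that
\begin{enumerate}[(i)]
\item $(\theta+D)|_E$ is pseudoeffective for every component $E$ of $X''_0$;
\item $\theta+dd^c\psi+[D|_S]\ge0$ on $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $X''_0$ by finitely many unit polydisks on which $t=c\,z_1^{b_1}\cdots z_r^{b_r}$, with $E_j=\{z_j=0\}$. On $X'_t$ the numbers $x_j=b_j\log|z_j|/\log|t/c|$ range over a simplex. The supremum of the psh function $\psi_i+C|z|^2$ over the set with given $x$ is convex in $x$. The set belonging to the $j$th vertex stays near a compact part of $E_j$ which meets no other component. Let $a_{E,i}$ be the supremum of $\psi_i$ over all the vertex sets belonging to $E$. Then
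\begin{equation}\label{convex}
\psi_i\le\sum_jx_j\,a_{E_j,i}+C.
\end{equation}
Put $D_{E,i}=b_E(a_{E,i}-a_{S,i})/(-\log|t_i|^2)$.

Suppose first that these numbers converge to numbers $D_E$. Near a point lying on $E$ only, the fiber consists of $b_E$ graphs, and we take the maximum of $\psi_i-a_{E,i}$ over them. By \eqref{convex} these functions are locally bounded above. They vanish at some point of a fixed compact set, so they subconverge to some $\psi_E\not\equiv-\infty$. By \eqref{convex} again,
$$\theta+dd^c\psi_E+\big[(D-\tfrac{D_E}{b_E}X''_0)|_E\big]\ge0\quad\text{on }E.$$
For $E=S$, the convergence and the normalization show that $a_{S,i}$ is bounded. All the assertions follow.

If the $D_{E,i}$ were unbounded, we could apply this to $\psi_i/\max_E|D_{E,i}|$. We would get $D\ne0$ with $D_S=0$ and every $D|_E$ pseudoeffective. Some $E$ maximizing $D_E/b_E$ meets a component which does not, and then $-D|_E$ is the class of a nonzero effective divisor. This is impossible. The argument applies to arbitrary sequences, so the bounds are uniform.
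\end{proof}

\section{Transport of K\"ahler classes}\label{s-transport}

Consider a smooth family of manifolds in the class $\Cc$ and a path in its base. A family of $(p,q)$-classes along the path is \emph{parallel} if its Gauss--Manin derivative has no $(p,q)$-component. For reasons of type, a product of parallel classes of total type $(n,n)$ is constant. Flat classes which keep their type, such as Chern classes, are parallel. Pull-back and push-forward preserve parallel classes.

For a manifold $Y$ let $s_p(Y)$ be the Segre classes of $T_Y$, so that $s_0=1$ and $s_1=K_Y$. Let $E_Y$ be the exceptional divisor of the blow-up of $Y\times Y$ along the diagonal, and put $\beta\boxplus\beta=\mathrm{pr}_1^*\beta+\mathrm{pr}_2^*\beta$. A \emph{tower} is a composite of blow-ups with smooth centers. By Hironaka's theorems, every modification of a manifold in the class $\Cc$ is dominated by a K\"ahler tower.

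\begin{prop}\label{transport}
There is a radius $I$ of $\Delta^*$ with the following property. Let $t\in I$, let $Y\to X'_t$ be a tower and let $\beta$ be a K\"ahler class on $Y$. After an arbitrarily small deformation of the tower and of $\beta$, with $t$ fixed, $Y=Y_1$ belongs to a smooth path of towers $Y_s\to X'_{st}$, $0<s\le1$, along which the parallel transport $\beta_s$ of $\beta$ stays K\"ahler. Identify the spaces $H^2(Y_s,\R)$ along the path, and fix a norm. Then:
\begin{enumerate}[(i)]
\item $\beta_s$ has a limit $\beta_0$ as $s\to0$, and the numbers $\beta_s^{n-p}\cdot s_p(Y_s)$ are constant.
\item There is $C$ such that for all $s$ and all $\eta\in H^2(Y_s,\R)$ of norm at most $1$, the class $C\beta_s+\eta^{1,1}$ is K\"ahler, and every subvariety $Z\subset Y_s$ of dimension $d\ge2$ satisfies
$$\eta^{2,0}\cdot\eta^{0,2}\cdot\beta_s^{d-2}\cdot Z\le C\,\beta_s^d\cdot Z.$$
\item There is $\tau_0>0$ such that $\beta_s\boxplus\beta_s-\tau E_{Y_s}$ is K\"ahler for all $s$ and $0<\tau\le\tau_0$.
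\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. Parameter spaces.} There are countably many connected manifolds $B\to\Delta^*$, each with a projective modification $\Y\to\X'\times_\Delta B$ which is a smooth family of towers over a dense Zariski open set $B^\circ$, such that every tower over every $X'_t$ occurs over some $B^\circ$. They are built by induction on the length of the tower. Given $\Y\to B$, stratify its relative Barlet space, which has countably many components. For each stratum parametrizing smooth centers in fibers over $B^\circ$, resolve its closure and blow up the support of the universal cycle in the main component of the pull-back of $\Y$.

Let $\Sigma\subset\Delta^*$ be the countable set of critical values of all the maps $B\to\Delta^*$. If $t\notin\Sigma$, a K\"ahler tower over $X'_t$ extends along a local section of some $B$. By the stability of K\"ahler metrics we get a family $\X^K$ of K\"ahler towers over a small disk $U\ni t$.

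Over such a disk, every connected component of every $B|_U$ is proper. Indeed, suppose that this holds for $B$. The space $\Y\times_{\X'}\X^K$ is projective over $\X^K\times_UB$. Locally over $B$ its fibers therefore carry K\"ahler forms varying continuously, so cycles in a fixed homology class have locally bounded volume. By Bishop's theorem the irreducible components of its relative Barlet space are proper over $B|_U$. This property passes to the image $\Y$ as in \cite[\S4]{Fu}, and the induction continues.

\emph{Step 2. The path.} On $B^\circ|_U$ we have locally, outside a proper analytic subset, a smooth family $\hat Y_b\to Y_b$ of K\"ahler modifications, obtained by resolving the main component of $\Y\times_{\X'}\X^K$. On the open set where $Y_b$ is K\"ahler we also have the family $Y_b$ and the family of blow-ups of its diagonal. For each of these three K\"ahler families, remove from the base, locally, the analytic sets over which some component of the relative Barlet space is not open. At the remaining points every subvariety deforms to all nearby fibers. Along paths through such points, parallel transport preserves the K\"ahler and nef cones \cite[Theorem 0.9 and \S5]{DP}.

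Together with $B\setminus B^\circ$ we have removed countably many irreducible locally closed analytic sets $A\subset B$ of positive codimension. Add to $\Sigma$ the images of those contained in a fiber, and choose the radius $I$ disjoint from $\Sigma$. By Step 1 a lift of the radial vector field can be integrated over all of $I$. So each component of $B|_I$ is diffeomorphic to $I\times F$, where $F$ is a component of a fiber. Every $A$ meets it in real codimension at least two. Hence almost every path $I\times\{f\}$ avoids all the $A$. We take such a path passing close to the given tower, and a K\"ahler class $\beta_1$ close to $\beta$.

\emph{Step 3. Positivity.} The set of $s$ where $\beta_s$ is K\"ahler is open. Let $s_*>0$ be in its closure. The pull-back of $\beta_{s_*}$ to $\hat Y_{s_*}$ is nef by Step 2, so $\beta_{s_*}$ is nef \cite{Pa}. Let $Z\subset Y_{s_*}$ be a subvariety of dimension $d$. It is the image of a subvariety $\hat Z\subset\hat Y_{s_*}$, of dimension $d+e$ say. Let $\gamma_s$ be a parallel K\"ahler class on $\hat Y_s$ near $s_*$. The cycle $\hat Z$ deforms to nearby cycles $\hat Z_s$, whose images have dimension at least $d$. The constant $\beta_s^d\cdot\gamma_s^e\cdot\hat Z_s$ is thus positive, as one sees at a point where $\beta_s$ is K\"ahler. So $\beta_{s_*}^d\cdot Z>0$ for all $Z$, and $\beta_{s_*}$ is K\"ahler by \cite[Theorem 1.1]{CT}.

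The space $H^2(Y_s,\R)$ is the sum of $H$ and the span of the exceptional divisors. By Lemma \ref{hodge}(i), parallel transport converges to an isomorphism as $s\to0$. This gives (i). Statements (ii) and (iii) hold at $s=1$, where the inequality holds pointwise for forms. They propagate along the path by Step 2 and the constancy of products of parallel classes.
\end{proof}

\section{The volume of the limit: almost holomorphic sections}\label{s-volume}

Fix a model, a path as in Proposition \ref{transport}, and a sequence on it tending to $0$. Write $p_i:Y_i\to X'_{t_i}$ and $\beta_i$ for the towers and classes, and put $V=\beta_i^n$. We pass to subsequences freely.

A positive current in $\beta_i$ pushes forward to $\theta(p_{i*}\beta_i)+dd^c\psi$, and we call $\psi$ a \emph{potential} of it. The potential of a K\"ahler form is smooth off the centers of $p_i$ and tends to $-\infty$ along them. For a limit $\psi$ of normalized potentials put
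$$T_\psi=\theta+dd^c\psi+C_0[\partial S],\qquad\theta=\lim\theta(p_{i*}\beta_i).$$
By Lemma \ref{compact} these are positive currents in one class on $S$, if $C_0$ is a large integer.

Regularizing from above the upper envelope of all normalized potentials, we find a potential $v_i$ of a K\"ahler form in $\beta_i$ such that
\begin{equation}\label{envelope}
\psi\le v_i\le C-C_0h\quad\text{for all normalized potentials }\psi.
\end{equation}
We may assume that $v_i\to v$. Demailly's regularization \cite{De92} of $T_v$ gives positive currents $T_j\in\{T_v\}+\e_j\{\omega\}$, $\e_j\to0$, with analytic singularities. They are less singular than $T_v$, and their generic Lelong numbers along every prime divisor over $S$ converge to those of $T_v$. On a log resolution $S_j\to S$, the current $T_j$ is the sum of a divisor and a current with bounded potentials. Let $B_j$ be the nef class of the latter. This section proves:

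\begin{prop}\label{nogain}
$\limsup_jB_j^n\le V$.
\end{prop}

\subsection{K\"ahler forms on the nearby fibers}

\begin{lemma}\label{solve}
\begin{enumerate}[(i)]
\item Given $p>1$ and $A$, there is $C$ such that the following holds for every compact $K\subset S^\circ$ and all large $i$, depending on $K$. If $f\ge0$ is upper semicontinuous and supported in $K$, with $\int f\omega^n\le\frac12$ and $\|f\|_{L^p}\le A$, then $\beta_i$ contains a K\"ahler form $T$ with $T^n\ge Vf\omega^n$ whose normalized potential is at least $v_i-C$.
\item There is $C_1$ such that for every compact $K\subset S^\circ$, every $M$ and all large $i$, each K\"ahler form $T\in\beta_i$ with normalized potential $\psi$ satisfies
$$\int_{K\cap\{\psi\ge-M\}}\omega\wedge T^{n-1}\le C_1.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For normalized $\psi$, the limits of $\psi+C_0h$ lie in a compact family of quasi-psh functions on $S$. By Skoda's theorem and \cite{DK} there are $a,A'>0$, independent of $K$, with $\int_Ke^{-a(\psi+C_0h)}\omega^n\le A'$ for all normalized $\psi$ once $i$ is large. If instead $\sup(\psi-v_i)=0$, then $\int\psi\,d\nu_0\ge0$ by \eqref{envelope}, so $\int_Ke^{-a(\psi-v_i)}\omega^n$ is bounded too.

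Enlarge $f$ slightly to a smooth function. Complete $f\omega^n$ to a probability volume form $\nu$ on $Y_i$ by adding a multiple of $\nu_0$ and a sufficiently small positive form. By H\"older's inequality, Theorem \ref{uniform} applies with uniform constants to $\nu$ and the K\"ahler form with potential $v_i$. Take Yau's solution of $T^n=V\nu$.

(ii) Put $u=\max\{\psi+(C_0+2)h,\,h-M'\}$. For $M'$ large, $u$ equals the first entry near $K\cap\{\psi\ge-M\}$. It equals the second outside a compact set $K'\subset S^\circ$, on which it is bounded independently of $i$ and $\psi$. We have $dd^cu\ge-C\omega$ with $C$ independent of $M'$. On $K'$ the forms $d(\omega|_{X'_{t_i}})$ tend to zero with all derivatives. Stokes' theorem and the Chern--Levine--Nirenberg inequality therefore give
$$\int_{X'_{t_i}}\omega\wedge(C\omega+dd^cu)^{n-1}=\int_{X'_{t_i}}\omega\wedge(C\omega+dd^ch)^{n-1}+o(1).$$
The integral on the right is bounded independently of $K$, $M$ and $i$.
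\end{proof}

\begin{lemma}\label{margin}
There are $c>0$ and K\"ahler forms in $\beta_i$ which, on each compact $K\subset S^\circ$, exceed $c\,\omega$ outside a set whose measure tends to zero.
\end{lemma}

\begin{proof}
Put $c=V/(4nC_1)$ and fix $K$ and $\e>0$. Consider in $L^1(K)$ the convex set of forms $T-\gamma$, with $T\in\beta_i$ K\"ahler and $\gamma\ge0$. By a diagonal argument it suffices to show that its distance from $2c\,\omega$ is at most $\e$ for large $i$.

Otherwise the Hahn--Banach theorem gives a semipositive $(n-1,n-1)$-form $\Psi$ on $K$ with $\|\Psi\|_\infty\le1$ and $\int T\wedge\Psi\le2c\int\omega\wedge\Psi-\e$ for all $T$. At the cost of halving $\e$, we may cut $\Psi$ down to a compact set on which it is continuous and $v_i\ge-M$, with $M$ independent of $i$. Put $q=\int\omega\wedge\Psi\ge\e/4c$. Lemma \ref{solve}(i) gives $T$ with $T^n\ge\frac V{2q}\,\omega\wedge\Psi$ and potential at least $-M-C$ on the support of $\Psi$. Since $\omega\le(\tr_T\omega)T$, Lemma \ref{solve}(ii) yields
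$$q^2\le\int T\wedge\Psi\cdot\int(\tr_T\omega)\,\omega\wedge\Psi\le\frac{2qnC_1}V\int T\wedge\Psi.$$
So $\int T\wedge\Psi\ge2cq$, a contradiction.
\end{proof}

Let $\phi_i$ be the normalized potentials of these forms and $\phi$ a limit. Then $T_\phi\ge c\,\omega$ and $\phi\le v$. In particular,
\begin{equation}\label{big}
B_j-c\,\omega\ \text{ is pseudoeffective for all }j.
\end{equation}

\subsection{Counting sections}
An \emph{almost holomorphic line bundle with defect $\sigma$} is a smooth line bundle with a $(0,1)$-connection $\db$ such that $\db^2=-2\pi\sqrt{-1}\,\bar\sigma$, where $\sigma$ is a closed holomorphic $2$-form. A Hermitian metric determines a unitary connection with Chern form $\sigma+\Theta+\bar\sigma$. We call the $(1,1)$-part $\Theta$ the \emph{curvature}. Locally $\sigma=d\lambda$ with $\lambda$ holomorphic, and $\db+2\pi\sqrt{-1}\,\bar\lambda$ is a holomorphic structure with the same curvature. So singular metrics and multiplier ideals make sense. Below, a \emph{section} is a smooth $(n,0)$-form with values in the bundle.

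\begin{lemma}\label{upper}
There is $\epsilon_n>0$ with the following property. Let $L$ be an almost holomorphic Hermitian line bundle on a compact manifold $Y$ of dimension $n$. Suppose that its curvature $\Theta$ is a K\"ahler form and $|\sigma|_\Theta\le\epsilon_n$. Then a space of sections on which $\|\db g\|_\Theta\le\|g\|$ has dimension at most $\int_Ye^{c_1(L)+K_Y}\mathrm{Td}(Y)$.
\end{lemma}

\begin{proof}
The Bochner--Kodaira--Nakano identity holds for any unitary connection, and involves only the $(1,1)$-part of the curvature. It gives $\db\db^*+\db^*\db\ge2\pi q$ on $(n,q)$-forms. The square of $\mathsf D=\db+\db^*$ differs from this operator by $\db^2+\db^{*2}$, which has norm $O(\epsilon_n)$. So $\mathsf D^2\ge2$ on forms with $q$ odd. Hence the kernel of $\mathsf D$ on forms with $q$ even has dimension equal to the index, and the nonzero eigenvalues of $\mathsf D^2$ there are at least $2$. The given space thus projects injectively to the kernel. The Atiyah--Singer theorem computes the index.
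\end{proof}

\begin{lemma}\label{lower}
Let $T$ and $T'$ be cohomologous K\"ahler currents on $S$. Suppose that along every prime divisor over $S$ the generic Lelong number of $T'$ is at least that of $T$. For each $k$ let $\Lambda_k$ be an almost holomorphic line bundle with a singular metric $h_k$ of curvature $kT+R_k$, $R_k\ge0$. Suppose that the defects and the masses of the $R_k$ are bounded. Then there are a constant $C$ and finite-dimensional spaces $\mathcal E_k$ of sections of $\Lambda_k$ such that
$$\liminf_k\frac{n!}{k^n}\dim\mathcal E_k\ge\int_S(T'_\ac)^n,\qquad\|\db g\|_{\omega,h_k}\le C\|g\|_{h_k}\quad(g\in\mathcal E_k).$$
Moreover $|g|^2_{h_k}+|\db g|^2_{h_k}\in L^p$ for some $p>1$ depending on $k$.
\end{lemma}

\begin{proof}
Write $T'=T+dd^cw$. Consider the metrics $h_ke^{-kw}$ and $h_{k,s}=h_ke^{-\max\{kw-s,0\}}$, $s\in\R$. They all have curvature at least $c'k\omega$ for a fixed $c'>0$. The metrics $h_{k,s}$ and $h_k$ have the same Lelong numbers along all divisors over $S$. So they have the same multiplier ideal $\mathcal J$ \cite{BFJ1,GZ}.

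\emph{Step 1. Lowering the energy.} Fix a finite cover by coordinate balls $U_a$, a subordinate partition of unity $\chi_a$, and holomorphic structures on the $\Lambda_k|_{U_a}$ which differ from $\db$ by bounded forms. Take any of the above metrics. Given a section $g$, let $g_a$ be its orthogonal projection to the holomorphic sections on $U_a$. H\"ormander's estimate gives
$$\|g-g_a\|^2_{U_a}\le\frac Ck\big(\|\db g\|^2+\|g\|^2\big).$$
Call a space of sections of finite norm \emph{low} if $\|\db g\|^2\le\e_0k\|g\|^2$ on it, for a small fixed $\e_0$. For large $k$, the map $g\mapsto g'=\sum\chi_ag_a$ satisfies $\|g'-g\|\le\frac12\|g\|$ on a low space. Its image is then a space of the same dimension on which
\begin{equation}\label{reduced}
\|\db g'\|\le C\|g'\|,\qquad\|g_a\|_{U_a}\le C\|g'\|.
\end{equation}

\emph{Step 2. A low space for $h_ke^{-kw}$.} Choose a compact set carrying nearly all of $\int(T'_\ac)^n$, on which $T'_\ac$ is continuous and Lebesgue's differentiation theorem for $T'$ holds uniformly. Cover nearly all of it by disjoint coordinate cubes of side $R/\sqrt k$ which meet it. Discard the $O(k^{n-1/2})$ cubes on which $R_k$ has mass above $k^{1/2-n}$. After dilation by $\sqrt k$, the curvature on each remaining cube differs from a constant form $Q$ by a current of mass $o(1)$. Here $Q$ ranges over a compact set of positive forms. In a suitable holomorphic frame the metric is then $L^1_{\rm loc}$-close to the Gaussian one \cite{DK}.

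Let $\e>0$. For the Gaussian metric and large $R$, the cube carries a space of smooth compactly supported sections of dimension at least $(1-\e)\int Q^n/n!$ on which $\|\db g\|^2\le\e\|g\|^2$. This is the count of the lowest Landau level \cite[\S1]{De85}. The direct sum over the cubes has the required dimension, up to an arbitrarily small proportion, and it is low even for $\e_0/2$.

\emph{Step 3. Changing the metric.} As $s\to-\infty$, the metrics $e^{-s}h_{k,s}$ increase to $h_ke^{-kw}$. So the space of Step 2 is low for $h_{k,s}$ when $s\ll0$. The metrics $h_{k,s}$ and $h_{k,s+1}$ differ by a factor at most $e$. Hence, for large $k$, Step 1 turns a low space for the first into one for the second. We obtain spaces of the same dimension satisfying \eqref{reduced} for arbitrarily large $s$.

Take orthonormal bases and let $s\to\infty$. The pieces $g_a$ are locally bounded sections of the coherent sheaf $\mathcal J$, so they subconverge locally uniformly. By the open mapping theorem they are combinations of fixed local generators with convergent coefficients. Thus they converge in $L^2_{\rm loc}(h_k)$. Since $h_{k,s}$ increases to $h_k$, the limit sections are orthonormal and satisfy \eqref{reduced} for $h_k$. The last assertion is the strong openness theorem \cite{GZ}.
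\end{proof}

\subsection{Proof of Proposition \ref{nogain}}
We may assume that $B_j^n\to V'$. Solve the Calabi--Yau equation in K\"ahler classes close to $B_j$, with volume forms close to multiples of $\omega^n$. Add the divisorial part of $T_j$ and push forward to $S$. A limit is a current $T'_v\in\{T_v\}$ with $\int(T'_v)^n_\ac\ge V'$. By semicontinuity its Lelong numbers along all divisors over $S$ are at least those of $T_v$. Fix $\delta\in(0,1)$ and put
$$\varphi_i=(1-\delta)v_i+\delta\phi_i,\qquad T=(1-\delta)T_v+\delta T_\phi,\qquad T'=(1-\delta)T'_v+\delta T_\phi.$$
Let $\Omega_i\in\beta_i$ be the K\"ahler form with potential $\varphi_i$.

\emph{Step 1. Line bundles.} For each $k$ choose an integral class $\ell$ at bounded distance from $(k+k_0)\beta_0$. Let $\sigma_i$ be its $(2,0)$-part on $Y_i$. For large $i$ it is bounded independently of $k$ and $k_0$. By Proposition \ref{transport}(ii) and Proposition \ref{dominate}, we can fix $k_0$ such that for every $k$ and large $i$, the class $\ell^{1,1}-k\beta_i$ contains a K\"ahler form $\Omega'_i$ with $|\sigma_i|_{\Omega'_i}\le\epsilon_n$. Let $\rho_i$ be its normalized potential, and put $w_i=k\varphi_i+\rho_i$.

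Choose an almost holomorphic Hermitian line bundle $L_i$ on $X'_{t_i}$ of class $p_{i*}\ell$, with defect $\sigma_i$ and curvature $\theta(p_{i*}\ell^{1,1})$. Multiply the metric by $e^{-w_i}$, pull back, and twist by exceptional divisors. The result is a bundle of class $\ell$ on $Y_i$ with a smooth metric of curvature $k\Omega_i+\Omega'_i$.

By Lemma \ref{hodge}, the Chern forms of the $L_i$ converge on $S^\circ$ to a form which is smooth on $S$. Flat unitary line bundles on $S^\circ$ form a compact group. So after gauge transformations the $L_i$ subconverge on compact sets to a bundle $L^\circ$ on $S^\circ$. Near a point of $\partial S$, its connection differs from a flat unitary one by a smooth form. We take the Deligne extension, whose metric has Lelong numbers in $[0,1)$ along $\partial S$. By Lemma \ref{compact} we may assume that $w_i\to w$ almost everywhere. Twisting by a multiple of $\partial S$ and multiplying the metric by $e^{-w}$, we obtain $\Lambda_k$ as in Lemma \ref{lower}. Let $\mathcal E_k$ be the resulting space, with orthonormal basis $(g_b)$.

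\emph{Step 2. Moving the sections.} Fix $k$. In this step constants may depend on $k$, but not on $i$ or on the large number $M$. Put $u_i=w_i+Ch$, with $C$ so large that $u_i\le h+C'$. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. The set $U_i=\{u_i\ge-M-1\}$ lies in a compact subset of $S^\circ$ independent of $i$, and avoids the centers of $p_i$. So for $g\in\mathcal E_k$ we may regard $g^{(i)}=\chi(u_i+M)g$ as a section on $Y_i$.

Let $A_i$ be the closed subset of $U_i$ where $u_i\le-M$ or the inequality $\Omega_i>\delta c\,\omega$ fails. Put
$$f_i=1_{A_i}\sum_b\big(|g_b|^2+|\db g_b|^2\big)e^{-w_i}.$$
On $U_i$ the weight $e^{-w_i}$ is bounded independently of $i$. The limit $u$ of the $u_i$ is quasi-psh on $S$, so $\{u\le-M\}$ has exponentially small measure. Lemma \ref{margin}, the $L^p$ assertion of Lemma \ref{lower} and H\"older's inequality give $p>1$ and $a>0$ with
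\begin{equation}\label{small}
\limsup_i\|f_i\|_{L^p}\le Ce^{-aM}.
\end{equation}
By Lemma \ref{solve}(i) there is a K\"ahler form $\Omega''_i\in\beta_i$ with $f_i\omega^n\le C\|f_i\|_{L^p}(\Omega''_i)^n$, whose normalized potential satisfies $\psi_i\ge v_i-C\ge\varphi_i-C$. We equip the bundle on $Y_i$ with the weight $w_i+M^{-2}(\psi_i-\varphi_i)$. Its curvature is
$$\Theta_i=(k-M^{-2})\Omega_i+\Omega'_i+M^{-2}\Omega''_i.$$
On $U_i$ the functions $h$, $\varphi_i$ and $\psi_i$ are $O(M)$, so the weight has changed there by $O(1/M)$.

The $L^2$ norm of an $(n,1)$-form decreases when the metric increases. Let $\|g\|=1$. Using $\Theta_i\ge M^{-2}\Omega''_i$, the part of $\|\db g^{(i)}\|^2_{\Theta_i}$ coming from $A_i$ is at most
$$CM^2\|f_i\|_{L^p}\int_{U_i}(\omega+du_i\wedge d^cu_i)\wedge(\Omega''_i)^{n-1}\le CM^{n+3}\|f_i\|_{L^p}.$$
The last bound is the Chern--Levine--Nirenberg inequality on $X'_{t_i}$, in fixed charts of $\X''$, for the quasi-psh functions $u_i$ and $\psi_i+C_0h$ truncated at level $-CM$. By \eqref{small} this part tends to zero as $i\to\infty$ and then $M\to\infty$. In the same limit $\|g^{(i)}\|\to1$, by dominated convergence. Both limits are uniform in $g$.

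\emph{Step 3. Counting.} On $U_i\setminus A_i$ we have $g^{(i)}=g$ and $\Theta_i\ge\frac12k\delta c\,\omega$. By Lemma \ref{lower}, the remaining part of $\|\db g^{(i)}\|^2_{\Theta_i}$ is in the limit at most $C/k$, now with $C$ independent of $k$. So for $k$ large, and then $M$ and $i$ large, Lemma \ref{upper} gives
$$\dim\mathcal E_k\le\int_{Y_i}e^{\ell+K_{Y_i}}\mathrm{Td}(Y_i)=\frac{k^n}{n!}V+O(k^{n-1}).$$
The right side does not depend on $i$. Thus $(1-\delta)^nV'\le V$, and we let $\delta\to0$. \qed

\section{Deformation invariance of plurigenera}

\subsection{Semicontinuity of the canonical degree}
We keep the notation of Section \ref{s-volume}.

\begin{thm}\label{degree}
Let $\gamma$ be a smooth closed semipositive $(1,1)$-form on $S$ such that $K_S-\{\gamma\}$ is pseudoeffective. Then every limit $T=T_\psi$ of K\"ahler forms in the classes $\beta_i$ satisfies
$$\int_S\gamma\wedge T_\ac^{n-1}\le K_{Y_i}\cdot\beta_i^{n-1}.$$
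\end{thm}

\begin{proof}
Since $\psi\le v$, the current $T$ defines a positive current in $B_j$. Theorem \ref{volumes}(iii) gives
$$\int\gamma\wedge T_\ac^{n-1}\le\gamma\cdot B_j^{n-1}\le K_S\cdot B_j^{n-1}.$$
Pass to a subsequence with $B_j^n\to V'$ and $K_S\cdot B_j^{n-1}\to d'$, and put $d=K_{Y_i}\cdot\beta_i^{n-1}$. We must show that $d'\le d$.

For a class $\alpha$ on a manifold $Y$, or on a modification of it, put
$$\Phi_Y(\alpha,\tau)=\sum_{p=0}^n\binom{2n}{n+p}\tau^{n+p}\,(2\alpha)^{n-p}\cdot s_p(Y).$$
By the Segre formula, the K\"ahler class $\beta_i\boxplus\beta_i-\tau E_{Y_i}$ has volume
$$\mathrm v(\tau)=\binom{2n}nV^2-\Phi_{Y_i}(\beta_i,\tau),$$
which does not depend on $i$.

\emph{Step 1. A lower bound.} By Yau's theorem this class contains a K\"ahler form whose volume form is at least $(1-1/i)\mathrm v(\tau)\,\nu_0\times\nu_0$. Push it forward to $X'_{t_i}\times X'_{t_i}$, and normalize its potential $G_i$ by $\nu_0\times\nu_0$. Applying \eqref{envelope} in each variable gives $G_i(x,y)\le v_i(x)+v_i(y)$. So a limit is a positive current on $S\times S$ which is more singular than $T_v\boxplus T_v$. It has Lelong number at least $\tau$ along the diagonal, and absolutely continuous Monge--Amp\`ere mass at least $\mathrm v(\tau)$. Hence
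\begin{equation}\label{diag1}
\mathrm v(\tau)\le\vol(B_j\boxplus B_j-\tau E_{S_j})\quad\text{for all }j.
\end{equation}
Letting $\tau\to0$ gives $V\le V'$. So $V'=V$ by Proposition \ref{nogain}.

\emph{Step 2. An upper bound.} In this step all constants are independent of $j$ and of the small number $\tau$. Fix $C$ such that $C\,\omega\boxplus\omega-E_S$ is K\"ahler. By \eqref{big}, the class $B_j-C\tau\omega$ is big and exceeds $(1-O(\tau))B_j$ by a pseudoeffective class. By Fujita approximation \cite[\S3]{BDPP} and Theorem \ref{volumes}(i), it contains a K\"ahler current $R$ with analytic singularities whose nef part $B'$, on a log resolution, satisfies
$$B'^n\ge B_j^n-nC\tau\,\omega\cdot B_j^{n-1}-\tau^2,\qquad\omega\cdot B'^{n-1}\ge\omega\cdot B_j^{n-1}-O(\tau).$$
Put $B''=B'+C\tau\omega$. It is nef, and $B_j-B''$ is effective. Writing $K_S$ as a difference of K\"ahler classes, we get
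\begin{equation}\label{diag2}
B''^n\ge B_j^n-O(\tau^2),\qquad K_S\cdot B''^{n-1}=K_S\cdot B_j^{n-1}+O(\tau).
\end{equation}
The numbers $B''^{n-p}\cdot s_p(S)$ are bounded.

For $0<s\le\tau$, add to $R\boxplus R$ a K\"ahler form in $C\tau\,\omega\boxplus\omega-sE_S$. This gives a positive current in $B_j\boxplus B_j-sE_{S_j}$ with analytic singularities not containing $E_{S_j}$. It becomes a K\"ahler current after an arbitrarily small perturbation. Its mass on $E_{S_j}$ is $(2B''+s\xi)^{2n-1}$, where $\xi$ is the hyperplane class on the pull-back of the bundle of lines in $T_S$. This number equals $\frac1{2n}\partial_s\Phi_S(B'',s)$. Integrating Theorem \ref{volumes}(ii) over $s$, we obtain
\begin{equation}\label{diag3}
\vol(B_j\boxplus B_j-\tau E_{S_j})\le\binom{2n}n(B_j^n)^2-\Phi_S(B'',\tau).
\end{equation}

Combine \eqref{diag1}--\eqref{diag3} and let $j\to\infty$. Since $V'=V$, the terms of order $\tau^0$ and $\tau^n$ cancel. There remains $\tau^{n+1}(d'-d)\le O(\tau^{n+2})$, so $d'\le d$.
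\end{proof}

\subsection{Extension of pluricanonical forms}
Let $\mathcal R_m$ be the sheaf on $\Delta$ of relative meromorphic $m$-canonical forms on $\X'$ with poles only along the components of $X'_0$ which are exceptional over $\X$. It is a coherent subsheaf of $\pi_*\omega_{\X}^{[m]}$. It is locally free, and its rank is $P_m(X_t)$ for very general $t$.

A section of $\mathcal R_m$ restricts to a holomorphic form on the smooth part of $X_0$. This form is holomorphic on $S$, because $X_0$ has canonical singularities. It vanishes only if the section is divisible by $t$. So the images
$$R'_m\subset H^0(S,mK_S)$$
form a graded subalgebra, and $\dim R'_m$ is the very general value of $P_m(X_t)$. These spaces do not change under base change. We must show that the inclusions are equalities.

\begin{lemma}\label{extend}
Let $l>m$ and let $u_1,\dots,u_r$ be a basis of $R'_l\neq0$. If $s\in H^0(S,mK_S)$ satisfies
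$$\int_S|s|^2\Big(\sum|u_j|^2\Big)^{-(m-1)/l}<\infty,$$
then $s\in R'_m$.
\end{lemma}

\begin{proof}
The hypothesis does not depend on the smooth model $S$. Blow up $\X'$ so that $\mathcal R_l$ gives a decomposition $l(K+S)\sim G+N$. Here $G$ is a general member of a free linear system, $N$ has effective horizontal part and does not contain $S$, and the union of $G$, $N$ and the central fiber is snc. Put
$$L=(m-1)(K+S)-\big\lfloor\tfrac{m-1}lN\big\rfloor.$$
The hypothesis says that $s\in H^0(S,K_S+L)$.

The bundle $L$ is $\Q$-linearly equivalent to an snc divisor with coefficients in $[0,1)$. Take the associated cyclic cover, which has rational singularities, and a semistable reduction $\mathcal W$ of it. Then $R^1\pi_*\Oc(K+L)$ is a direct summand of $R^1\pi_*\omega_{\mathcal W}$. The central components of $\mathcal W$ are in the class $\Cc$, so this sheaf is locally free, as in the proof of Lemma \ref{hodge}. Thus multiplication by $t$ is injective on $R^1\pi_*\Oc(K+L)$. It factors through $R^1\pi_*\Oc(K+S+L)$. Hence $s$ lifts to a section of $K+S+L$, and this defines a section of $\mathcal R_m$.
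\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proof}
We may assume that $\kappa':=\kappa(S)\ge0$, since otherwise there is nothing to extend.

\emph{Step 1. The general fiber.} Let $t\in I$. Theorem \ref{degree} with $\gamma=0$ gives $K_Y\cdot\beta^{n-1}\ge0$ for every K\"ahler class on every tower $Y$ over $X'_t$. This excludes case (ii) of Theorem \ref{mmp}. Indeed, there the sum of a K\"ahler class of the base and a small K\"ahler class of $Y'$ would give a nef class with $K_Y\cdot\beta^{n-1}<0$. So $X'_t$ has a model $Y'$ with $K_{Y'}$ semiample.

Taking $t\in I$ very general, we find $l_0$ such that the $l_0$th Veronese subring of the canonical ring of a very general fiber is generated in degree one. Let $\kappa$ be the Kodaira dimension of such a fiber. Resolve the map given by $\mathcal R_{l_0}$ and its image, and repeat the semistable reduction. We may then assume that the map is a morphism $\X'\to\Zc'$ with connected general fibers, where $\Zc'$ is projective over $\Delta$ and smooth over $\Delta^*$. Let $P\in H$ be $1/l_0$ times the hyperplane class. It is of type $(1,1)$ on every fiber.

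Choose $I$ anew, a very general $t\in I$, and a K\"ahler tower $Y$ over $X'_t$ which dominates $Y'$. Then $P$ is the pull-back of $K_{Y'}$. Let $\alpha$ be the pull-back of a K\"ahler class of $Y'$. The divisor $K_Y-P$ is exceptional over $Y'$, and $P^{\kappa+1}=0$. Expanding, we get
$$n\,K_Y\cdot(P+\e\alpha)^{n-1}=n\,P\cdot(P+\e\alpha)^{n-1}\le\kappa\,(P+\e\alpha)^n.$$
Transport a K\"ahler class very close to $P+\e\alpha$. For every small $\e>0$ we obtain a sequence with
\begin{equation}\label{slope}
n\,K_{Y_i}\cdot\beta_i^{n-1}\le(\kappa+\e)\beta_i^n,\qquad p_{i*}\beta_i=P+O(\e).
\end{equation}

\emph{Step 2. The base.} Fix $\delta>0$ and a large, sufficiently divisible $l$. Modify $\Zc'$ over $0$ to a manifold $\Zc$ on which $\mathcal R_l$ defines a morphism near the central fiber $Z_0$. Let $Q$ be $1/l$ times its hyperplane class, and $e=Q^\kappa\cdot Z_t$. The number $e$ does not depend on $l$, and $\dim R'_l\sim e\,l^\kappa/\kappa!$. By Fujita approximation for graded algebras \cite{KK}, the image of $S$ under the map given by $R'_l$ has dimension $\kappa$ and degree at least $e\,l^\kappa/(1+\delta)$. So $S$ dominates a component $Z_S$ of $Z_0$, and
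\begin{equation}\label{fujita}
e\le(1+\delta)\,Q^\kappa\cdot Z_S.
\end{equation}

The canonical ring $R(S)$ is finitely generated by Theorem \ref{mmp}. Choose a smooth projective variety $W$ with a birational morphism to $\operatorname{Proj}R(S)$ and a morphism onto $Z_S$. This is possible because $\mathbb C(Z_S)$ is algebraic over a subfield of $\mathbb C(W)$, and $\mathbb C(W)$ is algebraically closed in $\mathbb C(S)$. Let $M$ be the pull-back to $W$ of the $\Q$-line bundle $\Oc(1)$. Then $M\sim_\Q Q+F$, where $lF\ge0$ is the fixed divisor of $R'_l\subset H^0(W,lM)$. Finally choose a model with morphisms $f:\X''\to\Zc$ and $S\to W$. The fibers of $f$ are connected.

\emph{Step 3. Vertical divisors.} Let $D$ be an $\R$-divisor supported on $X''_0$ such that $(f^*Q+D)|_E$ is pseudoeffective for all $E$. We claim that there is a class $Q'$ on $Z_S$, bounded in terms of $D$, such that
\begin{equation}\label{vertical}
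f^*Q'-(f^*Q+D)|_S\ \text{ is effective},\qquad Q'\cdot Q^{\kappa-1}\le(1+\delta)\,Q^\kappa\cdot Z_S\ \text{ if }\kappa\ge1.
\end{equation}

For each component $\Gamma$ of $Z_0$, let $d_\Gamma$ be the minimum of $D_E/\mathrm{mult}_Ef^*\Gamma$ over the $E$ which dominate $\Gamma$. Put $D_Z=\sum d_\Gamma\Gamma$ and $D'=D-f^*D_Z$. Each $\Gamma$ is dominated by a component $E_\Gamma$ with coefficient zero in $D'$.

Suppose that $\max_ED'_E/b_E>0$, and call $E$ maximal if it attains this maximum. On a maximal $E$, the class $-D'|_E$ is represented by an effective divisor whose support is the intersection of $E$ with the nonmaximal components. Restricting to general fibers of $E\to f(E)$ shows that this divisor does not dominate $f(E)$. Now take a maximal $E$ with $\dim f(E)$ largest, and a general point $z\in f(E)$. The connected fiber $f^{-1}(z)$ meets $E$ and some $E_\Gamma$, which is nonmaximal. So it meets $E_1\cap E_2$ for a maximal $E_1$ and a nonmaximal $E_2$. Then $f(E_1\cap E_2)=f(E)=f(E_1)$, a contradiction.

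Thus $D'\le0$. Restricting to $E_\Gamma$ shows that $(Q+D_Z)|_\Gamma$ is pseudoeffective for every $\Gamma$. Since $S$ dominates $Z_S$, its coefficient in $D'$ is nonnegative, hence zero. So $Q'=(Q+D_Z)|_{Z_S}$ has the first property in \eqref{vertical}. The second follows from $(Q+D_Z)\cdot Q^{\kappa-1}\cdot Z_0=e$ and \eqref{fujita}.

\emph{Step 4. Volumes on $W$.} Suppose that $\kappa'=\dim W\ge1$. Let $A$ and $A'$ be ample classes on $W$ with $M-A'$ effective. By Yau's theorem they contain K\"ahler forms $\gamma$ and $\gamma'$ with $\gamma'^{\kappa'}=\lambda\gamma^{\kappa'}$, where $\lambda=A'^{\kappa'}/A^{\kappa'}$. On $S$ put $\Psi=\gamma^{\kappa'-1}\wedge\omega^{n-\kappa'}$, and let $\nu$ be the probability measure proportional to $\gamma\wedge\Psi$.

Take a sequence as in \eqref{slope}. By Yau's theorem on the $Y_i$ there is a limit $T$ with $T_\ac^n\ge V\nu$. Theorem \ref{degree} gives
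$$\int_S\tr_{T_\ac}\gamma'\,d\nu\le\kappa+\e.$$
Apply Lemma \ref{compact}, representing $p_{i*}\beta_i$ by a smooth form in $f^*Q$ plus $\theta(p_{i*}\beta_i-P)$. It gives divisors $D_\e$, bounded independently of $\e$, such that
$$\int_ST_\ac\wedge\Psi\le(f^*Q+D_\e)|_S\cdot\Psi+O(\e).$$
Any limit $D$ of the $D_\e$ as $\e\to0$ satisfies the hypothesis of Step 3.

At a general point of $S$, let $N$ be the $\omega$-orthogonal complement of the tangent space to the fiber of $S\to W$. By the inequality of arithmetic and geometric means,
$$\frac{T_\ac\wedge\Psi}{\gamma\wedge\Psi}\cdot\tr_{T_\ac}\gamma'\ \ge\ \frac1{\kappa'}\tr_\gamma(T_\ac|_N)\cdot\tr_{T_\ac|_N}\gamma'\ \ge\ \kappa'\lambda^{1/\kappa'}.$$
Integrate the square root against $\nu$, use the Cauchy--Schwarz inequality, and let $\e\to0$. We get
\begin{equation}\label{final}
\kappa'\left(\frac{A'^{\kappa'}}{A^{\kappa'}}\right)^{1/\kappa'}\le\kappa\,\frac{Q'\cdot A^{\kappa'-1}}{A^{\kappa'}}\quad\text{on }W,
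\end{equation}
where $Q'$ satisfies \eqref{vertical} and lies in a bounded set independent of $A$ and $A'$.

Take $A=Q+xA'$ and let $x\to0$. Both $Q$ and $Q'$ come from $Z_S$, which has dimension $\kappa$, so the right side of \eqref{final} stays bounded. If $\kappa'>\kappa$, the left side would tend to infinity. Hence $\kappa'=\kappa$. Letting also $A'\to M$, we find
\begin{equation}\label{MQ}
M^\kappa\le(1+\delta)^\kappa Q^\kappa\quad\text{on }W.
\end{equation}

\emph{Step 5. Conclusion.} Let $s\in H^0(S,mK_S)$. If $\kappa'=0$, the integral in Lemma \ref{extend} is a multiple of $\int|s|^{2/m}$, which is finite. So let $\kappa'\ge1$, and fix a rational $\e'>0$. The classes $Q$ and $M$ are nef and big, and $M-Q$ is effective. By \eqref{MQ} and Diskant's inequality \cite[Theorem F]{BFJ2} (trivially if $\kappa=1$), the class $Q-(1-\e')M$ is big once $\delta$ is small in terms of $\e'$ and $\kappa$. This means that $F\le\e'G$ for an effective $\Q$-divisor $G\sim_\Q M$, which comes from $\operatorname{Proj}R(S)$.

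Fix a K\"ahler resolution $S_0$ of $X_0$ which maps to $\operatorname{Proj}R(S)$ and does not depend on $l$. The multiplicities of all such $G$ on $S_0$ are bounded. So for small $\e'$ the multiplier ideal of $(m-1)\e'G$ on $S_0$ is trivial. Moreover $s$ vanishes along $m$ times the asymptotic fixed part of $K_{S_0}$. Hence the integral in Lemma \ref{extend} is finite, and $s\in R'_m$.

So $P_m(X_0)$ equals the very general value of $P_m(X_t)$ near $0$. The same holds at every point of $\Delta$, and the theorem follows. \qed

\appendix
\section{K\"ahler forms dominating a holomorphic two-form}\label{app}

A semipositive $(1,1)$-form $\gamma$ \emph{dominates} a $(2,0)$-form $\sigma$ if
$$2|\sigma(\xi,\zeta)|\le|\xi|^2_\gamma+|\zeta|^2_\gamma$$
for all $(1,0)$-vectors $\xi,\zeta$. For $\gamma>0$ this means that the operator norm $|\sigma|_\gamma$ is at most $1$. A positive current dominates $\sigma$ if its absolutely continuous part does so almost everywhere. Such currents form a weakly closed convex set, stable under adding positive currents.

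\begin{prop}\label{dominate}
Let $\beta$ be a K\"ahler form and $\sigma$ a holomorphic $2$-form on a compact manifold $Y$ of dimension $n$. Suppose that
$$\int_Z\sigma\wedge\bar\sigma\wedge\beta^{d-2}\le\int_Z\beta^d$$
for every subvariety $Z$ of dimension $d\ge2$. Then $C\{\beta\}$ contains a K\"ahler form which dominates $\sigma$, where $C$ depends only on $n$.
\end{prop}

\begin{proof}
We show by induction on $d$ that for each analytic set $Z$ of dimension at most $d$, the class $C_d\{\beta\}$ contains a K\"ahler form dominating $\sigma$ on a neighborhood of $Z$ in $Y$. The induction starts with the empty set. Let $\tilde Z$ be the disjoint union of K\"ahler resolutions of the $d$-dimensional components, isomorphic over the smooth part of $Z$. Steps 1 and 2 are done on each component, and are trivial for $d\le1$.

\emph{Step 1. A current on $\tilde Z$.} Let $\beta'$ be a K\"ahler class close to $\{\beta\}$. We claim that $C\beta'$ contains a positive current dominating $\sigma$, with $C=C(d)$. If not, the Hahn--Banach theorem gives a positive $(d-1,d-1)$-form separating the two convex sets. Write it as $\gamma^{d-1}$ with $\gamma$ Hermitian. Since $|\sigma|_\gamma\gamma$ dominates $\sigma$, we have
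$$C\int T\wedge\gamma^{d-1}<q:=\int|\sigma|_\gamma\gamma^d\quad\text{for all K\"ahler forms }T\in\beta'.$$
Choose a smooth $f>|\sigma|_\gamma$ with $\int f\gamma^d\le2q$, and solve $T^d=\mathrm{const}\cdot f\gamma^d$. Pointwise $|\sigma|_T^2T^d\le C'\sigma\wedge\bar\sigma\wedge T^{d-2}$, so the hypothesis gives $\int|\sigma|^2_Tf\gamma^d\le4C'q$. Also $|\sigma|_\gamma\le(\tr_\gamma T)|\sigma|_T$. By H\"older's inequality,
$$q\le\Big(\int(\tr_\gamma T)\gamma^d\Big)^{2/3}\Big(\int|\sigma|_T^2f\gamma^d\Big)^{1/3}\le(dq/C)^{2/3}(4C'q)^{1/3}.$$
This is false for large $C$. Letting $\beta'\to\{\beta\}$, we get a positive current $C\beta+dd^c\varphi$ dominating $\sigma$, with $\varphi\le0$.

\emph{Step 2. Smoothing.} We follow \cite{BK} and \cite[\S4]{Che}. Choose a function $\psi_0$ on $\tilde Z$ with logarithmic poles exactly over the singular set of $Z$, such that $\beta+dd^c\psi_0$ exceeds a K\"ahler form $\omega_0$. For small $c>0$ and $r\to0$, put $\varphi_r=\max\{\varphi,c\log r\}$.

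In each chart of a fixed cover, convolve a local potential of $C\beta+dd^c\varphi_r$ at scale $r$. The oscillation of $\varphi_r$ is at most $c|\log r|$. Suprema over balls are convex in the logarithm of the radius, so the slopes at scale $r$ are $O(c)$. Hence the resulting regularizations of $\varphi_r$ differ by $O(c)$ on overlaps. Add cut-off functions of size $O(c)$ and take a regularized maximum. This gives a smooth $\tilde\varphi$ such that $C\beta+dd^c\tilde\varphi$ is at each point at least a convex combination of the convolved forms, minus $O(c)\omega_0$. We fix $c$ so that this loss is at most $\omega_0/2$.

By Siu's theorem, the points where $\varphi$ has Lelong number at least $c/8$ form a proper analytic set $Z_1$. On a compact set $K$ disjoint from $Z_1$, the convolution of $\varphi$ is at least $\frac c2\log r$ for small $r$, by Dini's theorem. So $\{\varphi>c\log r\}$ carries at least half of the mass of the convolution kernel. On this set $C\beta+dd^c\varphi_r$ dominates $\sigma$. Therefore $(C+1)\beta+dd^c(\tilde\varphi+\psi_0)$ is positive, and dominates $\sigma/3$ on $K$ for small $r$.

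\emph{Step 3. Induction.} Let $Z_2$ be the union of the image of $Z_1$, the singular set of $Z$ and the components of lower dimension. By induction a K\"ahler form $\Omega'\in C_{d-1}\{\beta\}$ dominates $\sigma$ on a neighborhood $U$ of $Z_2$. Use Step 2 with $K=Z\setminus U$, and let $u$ be a regularized maximum of $\tilde\varphi+\psi_0$ and a very negative constant. Extend $u$ to a smooth function on $Y$ which is constant near the singular set and the lower-dimensional components of $Z$. If $Z=Y$, put $\Omega''=(C+2)\beta+dd^cu$.

Otherwise let $G$ be a quasi-psh function with logarithmic poles along the ideal of $Z$ and $e^G$ smooth \cite[Lemma 2.1]{DP}. For large $A$, the form $(C+2)\beta+dd^c(u+Ae^G)$ is positive near $Z$ and dominates $\sigma/4$ near $K$, because it is very large in the normal directions. Take a regularized maximum of $u+Ae^G$ with $\e G+A'$, for small $\e$ and large $A'$. This gives a K\"ahler form $\Omega''\in(C+2)\{\beta\}$ on $Y$ with the same property near $K$.

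In both cases $\Omega'+4\Omega''$ dominates $\sigma$ near $Z$.
\end{proof}

\begin{thebibliography}{LPWZ}
\small
\bibitem[BK]{BK} Z. B\l ocki, S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).
\bibitem[Bo]{Bo} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).
\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem[BEGZ]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).
\bibitem[BFJ1]{BFJ1} S. Boucksom, C. Favre, M. Jonsson, \emph{Valuations and plurisubharmonic singularities}, Publ. RIMS 44 (2008).
\bibitem[BFJ2]{BFJ2} S. Boucksom, C. Favre, M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).
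\bibitem[Che]{Che} G. Chen, \emph{The J-equation and the supercritical deformed Hermitian--Yang--Mills equation}, Invent. Math. 225 (2021).
\bibitem[CRW]{CRW} J. Chen, S. Rao, K. Wang, \emph{Matsumura's extension problem for pluricanonical forms in K\"ahler families II}, arXiv:2612.37333.
\bibitem[Chi]{Chi} I. Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016).
\bibitem[CT]{CT} T. Collins, V. Tosatti, \emph{K\"ahler currents and null loci}, Invent. Math. 202 (2015).
\bibitem[De85]{De85} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier 35 (1985).
\bibitem[De92]{De92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).
\bibitem[DK]{DK} J.-P. Demailly, J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).
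\bibitem[DP]{DP} J.-P. Demailly, M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).
\bibitem[DGG]{DGG} E. Di Nezza, V. Guedj, H. Guenancia, \emph{Families of singular K\"ahler--Einstein metrics}, J. Eur. Math. Soc. 25 (2023).
\bibitem[FLR]{FLR} J. Feng, Y. Li, S. Rao, \emph{Aspects of deformation invariance of plurigenera of K\"ahler varieties}, arXiv:2610.17817.
\bibitem[Fu]{Fu} A. Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. RIMS 14 (1978).
\bibitem[HW]{HW} C. Hacon, P. Wang, \emph{Termination of the K\"ahler MMP with scaling}, arXiv:2611.29683.
\bibitem[HX]{HX} C. Hacon, L. Xie, \emph{On the K\"ahler MMP and the transcendental base-point-free theorem}, arXiv:2607.24986.
\bibitem[HL1]{HL1} Z. Hu, K. Liu, \emph{Invariance of log plurigenera in families of compact K\"ahler manifolds}, arXiv:2611.34933.
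\bibitem[HL2]{HL2} Z. Hu, K. Liu, \emph{Good minimal models and termination with scaling for compact K\"ahler pairs}, arXiv:2611.41013.
\bibitem[Ii]{Ii} S. Iitaka, \emph{Deformations of compact complex surfaces II}, J. Math. Soc. Japan 22 (1970).
\bibitem[KK]{KK} K. Kaveh, A. Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012).
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Deformations of varieties of general type}, Milan J. Math. 89 (2021).
\bibitem[La]{La} L. Laeng, \emph{Estimations spectrales asymptotiques en g\'eom\'etrie hermitienne}, Thesis, Grenoble, 2002.
\bibitem[Le]{Le} M. Levine, \emph{Pluri-canonical divisors on K\"ahler manifolds}, Invent. Math. 74 (1983).
\bibitem[Li]{Li} Yang Li, \emph{Uniform Skoda integrability and Calabi--Yau degeneration}, Anal. PDE 17 (2024).
\bibitem[LR]{LR} Yi Li, S. Rao, \emph{Invariance of plurigenera under the good Zariski decomposition assumption}, arXiv:2611.36175.
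\bibitem[LPWZ]{LPWZ} Yinji Li, M. P\u aun, Z. Wang, X. Zhou, \emph{Psh variation of singular K\"ahler--Einstein metrics and invariance of plurigenera for smooth K\"ahler families}, arXiv:2610.07826.
\bibitem[LW]{LW} K. Liu, X. Wan, \emph{Invariance of logarithmic plurigenera and adjoint volumes in K\"ahler families}, arXiv:2610.26519.
\bibitem[Nak]{Nak} I. Nakamura, \emph{Complex parallelisable manifolds and their small deformations}, J. Differential Geom. 10 (1975).
\bibitem[N87]{N87} N. Nakayama, \emph{The lower semi-continuity of the plurigenera of complex varieties}, Adv. Stud. Pure Math. 10 (1987).
\bibitem[N04]{N04} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.
\bibitem[OAI]{OAI} OpenAI, \emph{Log abundance for compact K\"ahler spaces under logarithmic Iitaka subadditivity}, and \emph{Orbifold and logarithmic Iitaka subadditivity}, preprints, 2026.
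\bibitem[Pa]{Pa} M. P\u aun, \emph{Sur l'effectivit\'e num\'erique des images inverses de fibr\'es en droites}, Math. Ann. 310 (1998).
\bibitem[PS]{PS} C. Peters, J. Steenbrink, \emph{Mixed Hodge structures}, Springer, 2008.
\bibitem[Po]{Po} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016).
\bibitem[Ra]{Ra} S. Rao, \emph{Upper semicontinuity of algebraic dimension I: cycle spaces and torsion}, arXiv:2407.02022, Appendix A.
\bibitem[RT]{RT} S. Rao, I-H. Tsai, \emph{Invariance of plurigenera and Chow-type lemma}, arXiv:2011.03306.
\bibitem[S98]{S98} Y.-T. Siu, \emph{Invariance of plurigenera}, Invent. Math. 134 (1998).
\bibitem[S02]{S02} Y.-T. Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, Complex Geometry (G\"ottingen, 2000), Springer, 2002.
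\bibitem[Ta]{Ta} S. Takayama, \emph{On the invariance and lower semi-continuity of plurigenera of algebraic varieties}, J. Algebraic Geom. 16 (2007).
\bibitem[To]{To} V. Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.
\bibitem[WN]{WN} D. Witt Nystr\"om, \emph{Deformations of K\"ahler manifolds to normal bundles and restricted volumes of big classes}, J. Differential Geom. 128 (2024).
\end{thebibliography}
\end{document}
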